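# Bounded domain wall energies in two dimensional Ising spin glasses with an arbitrarily small continuous part

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the stiffness exponent of the two dimensional Ising spin glass satisfies $\theta\le0$ for a wide class of symmetric coupling distributions, which may have atoms and any number of peaks. The class contains the $\pm J$ model in which an arbitrarily small fraction $f$ of the couplings is broadened. For that model the root mean square domain wall energy is at most $Cf^{-1/2}$ on $L\times L$ cylinders, and at most $Cf^{-1/2}\ln L$ on the torus. The best rigorous bound we know of in the literature is $\theta\le1/2$.

---

The sign of the stiffness exponent $\theta$ is believed to decide whether a spin glass orders at positive temperature [1,2]. In two dimensions our knowledge of this sign comes from numerical work. Gaussian couplings give $\theta=-0.2793(3)$ [3], whereas for $\pm J$ couplings the domain wall energy saturates [4]. Amoruso, Marinari, Martin and Pagnani [5] organized such observations into three classes. Their first class should contain every distribution with a continuous part, however singular the rest may be. They tested this on a "broadened bimodal" (BB) distribution, in which 80% or 90% of the couplings still equal $\pm1$.

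Rigorous results lag far behind. The variance of the domain wall energy is at most proportional to the area of the boundary [6,7] (see also [8]). This is the Fisher–Huse bound $\theta\le(d-1)/2$ [2], which in the plane allows growth as $L^{1/2}$.

Here we lower the bound to $\theta\le0$. The result holds for the BB distribution at every positive broadened fraction. On the cylinder it holds for any symmetric distribution of finite variance mixed with any positive amount of Gaussian. We do not prove that $\theta$ is strictly negative, and purely quantized couplings are not covered.

***The model, the results and our method —*** We consider $H=-\sum_{\langle ij\rangle}J_{ij}S_iS_j$ on the square lattice, with independent couplings drawn from a symmetric distribution. The $x$ direction has length $L\ge3$. In the $y$ direction we take either $L'$ rows with free boundaries (the cylinder, as in [4]) or $L$ rows with periodic boundaries (the torus, as in [5]).

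Let $\delta E=E_0^{(P)}-E_0^{(AP)}$ be the difference of ground state energies between periodic and anti-periodic conditions in $x$. Its law is symmetric. We write $\Delta E$ for its standard deviation and set $\theta=\limsup \ln\Delta E/\ln L$ for square samples.

Let $F(\lambda)=\mathrm{Prob}(|J|>\lambda)$, and let $p$ be the density of the absolutely continuous part of the law of $|J|$. Our main hypothesis is that, for some $a>0$ and $B\ge1$ and almost every $\lambda>0$,

$$F(\lambda)\le Be^{-\lambda/a},\qquad F(\lambda)^2\le aBe^{-\lambda/a}\,p(\lambda). \tag{1}$$

**Theorem.**

(a) *Under (1), on the cylinder and for $|s|\le L/(4a)$,*

$$\mathbb E\,e^{s\,\delta E}\le e^{16Ba^2s^2L'/L},\qquad\text{hence}\qquad \Delta E^2\le32Ba^2\,\frac{L'}{L}. \tag{2}$$

(b) *Instead of (1), assume only that $p\ge\eta>0$ on an interval $[0,a]$ with $\mathrm{Prob}(|J|\le a)>1/2$. Then $\delta E$ is tight on $L\times L$ cylinders, and $\Delta E$ is bounded if $\mathbb EJ^2<\infty$.*

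(c) *Under (1), on the torus, $\Delta E\le Ca\sqrt B\,\ln L$ with a universal constant $C$.*

In the BB distribution a coupling equals $\pm1$ with probability $1-f$. Otherwise it is a unit Gaussian centered on $\pm1$. For $\lambda<1$ we have $F\le1$ and $p\ge{\rm const}\times f$, and for $\lambda\ge1$ both $F$ and $F^2/p$ have Gaussian tails. So (1) holds with $a=1$ and $B={\rm const}/f$. Condition (1) also holds for any bounded law convolved with a Gaussian of any width.

The proof expresses the law of the defect energies as a sum over sequences of mergers of plaquettes. We embed this sum in a larger family whose exponential moments are known exactly, and then find a member of the family that dominates it term by term.

The ingredients have classical sources. The dual formulation is that of [9], and the nested odd sets come from the work of Edmonds and Johnson [10] and Sebő [11]. The contraction of directed cycles is the algorithm of Chu, Liu and Edmonds [12], recently studied with random costs by Ray and Sen [13]. Flows of finite energy were used in a similar spirit by Sabot [14] for walks in a Dirichlet environment.

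***From spins to joins —*** Let $G$ be a finite connected graph without loops, with $n\ge2$ vertices and edge lengths $\ell_e\ge0$. Multiple edges are allowed. For a vertex set $X$ of even size, an *$X$-join* is a set of edges whose vertices of odd degree are exactly $X$. Let $\tau(X)$ be the least length of an $X$-join.

Choose $T$ uniformly among the vertex sets of odd size, independently of the lengths, and define the *heights*

$$h_x=\tau(T\triangle\{x\}).$$

Give each edge an orientation $e=uv$ and put $\nabla_eh=h_v-h_u$. The theorem will follow from a single inequality.

**Proposition.** *Let the lengths be independent, and let $j_e$ be real numbers with $|j_e|\le1/(2a)$. Suppose that the law of $\ell_e$ satisfies (1) whenever $j_e\neq0$. Then*

$$\mathbb E\exp\Big(\sum_ej_e\nabla_eh\Big)\le\exp\Big(4Ba^2\sum_ej_e^2\Big). \tag{3}$$

In the spin glass, $G$ is the dual lattice and $\ell_e=|J_e|$. The frustrated faces form a uniformly distributed even set $T_0$, independent of the lengths (a vanishing coupling is given a random sign). On a planar lattice the possible sets of unsatisfied bonds are exactly the $T_0$-joins. Thus $E_0=-\sum_e\ell_e+2\tau(T_0)$.

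***Merging histories —*** Fix distinct real heights $h_v$. They matter only up to a common shift, and $dh$ denotes Lebesgue measure with one of them held fixed.

A level $t$ rises from $-\infty$, and vertex $v$ *arrives* at $t=h_v$. An edge $e=uv$ is *present* once both its ends have arrived. We then set

$$\lambda_e(t)=2t-h_u-h_v\ge0 .$$

The two directions $uv$ and $vu$ of an edge are its *arcs*.

Each edge carries a number $j$ with $|j|\le1/(2a)$, a positive $C^2$ function $\Phi$, and a $C^1$ function $\Psi$, both on $[0,\infty)$. We require $\Phi,\Phi',\Phi'',\Psi,\Psi'$ to be $O(e^{-\lambda/a})$. Define

$$\varphi_{uv}=-\Phi'-j\Phi,\qquad\varphi_{vu}=-\Phi'+j\Phi,\qquad\kappa=\Phi''-j^2\Phi .$$

A *history* starts from the partition of the vertices into singletons and ends with a single block. It consists of moves made at increasing levels along present edges. In the weights below, the functions of edge $e$ are evaluated at $\lambda_e(t)$.

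- **(V)** When $v$ arrives, it is merged with $k\ge0$ different blocks, using one edge from $v$ to each. The weight is $\prod\Psi_e$.
- **(E)** Two blocks are merged using one edge. The weight is $(\kappa_e+2\Psi_e')\,dt$.
- **(C)** Some $k\ge2$ blocks are merged using $k$ distinct edges whose arcs form a directed cycle $D$ through these blocks. The weight is

$$\Big[\prod_{\alpha\in D}(\varphi_\alpha-\Psi_\alpha)-\prod_{\alpha\in D}(-\Psi_\alpha)\Big]dt .$$

Let $t_e$ be the level at which the ends of $e$ first lie in one block. Every edge not used in a move contributes a factor $\Phi_e(\lambda_e(t_e))$.

Let $W(h)$ be the total weight of all histories, integrated over the levels of the (E) and (C) moves. The weights may be negative, but the integrals converge absolutely.

***The function $\Psi$ can be chosen freely —*** We first show that **$W(h)$ does not depend on $\Psi$.**

We work in the vector space with the partitions $\pi$ as a basis, and use two kinds of operators.

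- $N_e\pi$ is $\pi$ with the blocks at the ends of $e$ merged. It is $0$ if these blocks coincide.
- For a nonempty set $C$ of arcs on distinct edges, $K_C\pi$ is $\pi$ with $C$ contracted, provided $C$ is a simple directed cycle in the contracted graph $G/\pi$. Otherwise it is $0$. A loop of $G/\pi$ counts as a cycle of length one.

Let $Z_t(\pi)$ be the weight of the partial histories that are in state $\pi$ at level $t$. We include in it a factor $\Phi_e$ for each edge still joining different blocks. This factor is evaluated at $\lambda_e(t)$ if $e$ is present, and at $|\nabla_eh|$ if not.

Put $\rho_\alpha=\varphi_\alpha/\Phi$ and $\psi=\Psi/\Phi$. Between arrivals,

$$\frac{dZ}{dt}=\Big[\sum_C\omega_CK_C-\sum_e(\rho_{uv}+\rho_{vu})+\sum_e\frac{\kappa_e+2\Psi_e'}{\Phi_e}N_e\Big]Z, \tag{4}$$

$$\omega_C=\prod_{\alpha\in C}(\rho_\alpha-\psi_\alpha)-\prod_{\alpha\in C}(-\psi_\alpha),$$

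where only present edges appear. The loop terms combine with the scalar term to give the factor $d\ln\Phi_e/dt=-(\rho_{uv}+\rho_{vu})$ for exactly those edges that join different blocks. At an arrival, $Z$ is multiplied by $\prod(1+\psi_eN_e)$, the product running over the edges that have just become present.

The $N_e$ commute, and $N_e^2=0=N_eK_CN_e$. Moreover

$$N_eK_C-K_CN_e=\begin{cases}-K_{C\cup\{uv\}}-K_{C\cup\{vu\}}&\text{if }e=uv\text{ is not an edge of }C,\\-N_e&\text{if }C\text{ is a single arc of }e,\\0&\text{otherwise.}\end{cases} \tag{5}$$

To check the first line, suppose that $C$ is already a cycle in $G/\pi$. If $e$ is a loop or a chord of $C$, both products vanish; otherwise they are equal. The only remaining contribution arises when contracting $e$ turns $C$ into a cycle. Then $C$ is a directed path between the ends of $e$, and exactly one arc of $e$ closes it. The other two lines follow directly from the definitions.

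Let $Z^0_t$ be the solution for $\Psi=0$, and set $U_t=\prod_{e\text{ present}}(1+\psi_eN_e)$. Conjugating by one factor of $U$ at a time and using (5), we obtain

$$UK_CU^{-1}=\sum_{D\supseteq C}\ \prod_{\alpha\in D\setminus C}(-\psi_\alpha)\,K_D ,$$

plus a term $-\psi_eN_e$ when $C$ is a single arc of $e$.

Multiply by $\prod_{\alpha\in C}\rho_\alpha$ and sum over $C$. The coefficient of $K_D$ is then $\omega_D$. Since $\dot UU^{-1}=\sum_e2\psi_e'N_e$, the coefficient of $N_e$ in the equation for $UZ^0$ is

$$\kappa/\Phi-(\rho_{uv}+\rho_{vu})\psi+2\psi'=(\kappa+2\Psi')/\Phi .$$

So $UZ^0$ solves (4). It also has the correct initial value and jumps, hence $Z_t=U_tZ^0_t$.

Finally, consider the one-block component of $(U_t-1)Z_t^0$. Each of its terms is a bounded quantity times some $\Psi_e(\lambda_e(t))$, which tends to zero as $t\to\infty$. This proves the claim.

***A sum rule —*** We next show that

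$$\int e^{\sum_ej_e\nabla_eh}\,W(h)\,dh=\prod_e\Phi_e(0). \tag{6}$$

We may take $\Psi=0$. Then (V) moves merge nothing, and we regard an (E) move as a directed cycle formed by the two arcs of one edge.

Give the arcs of each edge positive costs $c=c_{uv}$ and $c'=c_{vu}$, with the signed density

$$\partial_c\partial_{c'}\big[\Phi(c+c')e^{j(c-c')}\big]=\kappa(c+c')\,e^{j(c-c')} .$$

This density is integrable, with total mass $\Phi(0)$. Call a pair (heights, history) *compatible* with the costs if $c_{uv}\ge t_e-h_u$ for every arc, with equality exactly on the arcs used in moves.

Almost every cost vector has exactly one compatible pair; this is the construction of [12]. To see it, let $y_S$ be the range of levels during which the block $S$ exists, a singleton being born at its arrival. Then $t_e-h_u$ is the sum of $y_S$ over the blocks containing $u$ but not $v$.

For an arc $uv$ leaving $S$, define its reduced cost as $c_{uv}-\sum y_{S'}$, the sum running over the blocks $S'\subsetneq S$ that contain $u$. Compatibility says that $y_S$ is the least reduced cost of an arc leaving $S$, and that this arc is the one used when $S$ is merged.

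For existence, let each current block point along its cheapest arc, contract a cycle of pointers, and repeat. The resulting $y_S$ are positive and fix all levels up to a shift.

For uniqueness, suppose that the current blocks all belong to a given compatible history. The pointer of $S$ ends inside the block into which $S$ is next merged, its parent. Along a cycle of pointers the parents can therefore only shrink, so they all coincide. The cycle is thus a move of that history, and induction applies.

The change of variables from the levels to the $y_S$ has unit Jacobian, since it takes differences along a tree. The change from the $y_S$ to the costs of the used arcs is triangular with unit diagonal.

We now integrate over the costs of the unused arcs. At $c=t_e-h_u$ and $c'=t_e-h_v$ we have $c+c'=\lambda_e(t_e)$ and $c-c'=\nabla_eh$. An edge therefore gives $e^{j\nabla_eh}$ times $\Phi$, $\varphi_\alpha$ or $\kappa$, according as it has no used arc, the single used arc $\alpha$, or two used arcs. This is the left side of (6). The right side is the total mass.

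***The spin glass as a sum over histories —*** Assume for now that each length has a $C^1$ density $p$, that $F>0$, and that $F,p,p'$ are $O(e^{-\lambda/a})$. Choose

$$j=0,\qquad\Phi=F,\qquad\Psi=p/2 . \tag{7}$$

We claim that **$W(h)$ is then the probability density of the heights.**

With this choice the (E) moves and the even cycles have weight zero. An odd cycle, summed over its two directions, has weight $4\prod(p/2)$.

To a history we associate the following samples $(T,\ell)$. Used edges have $\ell_e=\lambda_e(t_e)$, and the others have $\ell_e>\lambda_e(t_e)$. A vertex belongs to $T$ exactly when its (V) move has $k$ even.

In this paragraph "block" means the outcome of a move, including a (V) move with $k=0$. By induction, every block contains an odd number of vertices of $T$. Let $y_S$ be the lifetime of $S$ and $t_*$ the last level, and give the final block lifetime zero. Then

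$$\sum_{S\ni x}y_S=t_*-h_x,\qquad\sum_{S:\ e\text{ leaves }S}y_S=\lambda_e(t_e)\le\ell_e . \tag{8}$$

A $(T\triangle\{x\})$-join must leave each block that does not contain $x$. By (8), its length is at least $\sum_{S\not\ni x}y_S$.

This bound is attained. In the last move, select used edges so that the constituent block containing $x$ meets none of them and every other constituent block meets exactly one. For an odd cycle, take alternate edges. For a (V) move, take all edges except the one leading to the block of $x$, if there is one; the parity at $v$ is correct by the definition of $T$.

Repeat this inside each constituent block, with $x$ replaced by the end of the selected edge if the block meets one. The resulting join consists of used edges. It leaves each block not containing $x$ exactly once, and it leaves no other block. Therefore

$$\tau(T\triangle\{x\})=\sum_{S\not\ni x}y_S=h_x+{\rm const}. \tag{9}$$

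So $(T,\ell)$ determines the heights up to a shift. It also determines the history, apart from the directions of its cycles. Indeed $(\ell_e+h_u+h_v)/2\ge t_e$, with equality exactly on used edges. The partition at level $t$ thus consists of the components formed by the edges with $(\ell_e+h_u+h_v)/2\le t$. Different histories consequently give disjoint sets of samples.

A history with $m$ cycles uses $n-1+m$ edges. The map from the $y_S$ to the lengths of these edges is block triangular. A (V) move contributes an identity block. A cycle contributes the block $\ell_i=y_i+y_{i+1}+(\text{earlier terms})$, whose determinant is $2$ because the cycle is odd.

Each $T$ has probability $2^{-(n-1)}$. The probability density of the history is therefore

$$2^{m-(n-1)}\prod_{\rm used}p\prod_{\rm unused}F=4^m\prod_{\rm used}\frac p2\prod_{\rm unused}F ,$$

which is its weight under (7). By (6) these probabilities add up to $\prod_eF_e(0)=1$. Almost every sample thus comes from a history, and the claim follows.

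We record one consequence for use on the torus. Let $\ell_{\max}$ be the largest length, and put

$$\Omega=2(\max h-\min h)+\ell_{\max}.$$

A block containing none of $r,x,y$ must be left by any join for $T\triangle\{r\}\triangle\{x\}\triangle\{y\}$. Using (8), (9) and $t_*\le\max h+\ell_{\max}/2$, we get

$$\tau(T\triangle\{r\}\triangle\{x\}\triangle\{y\})\ge\tau(T\triangle\{r\})-\Omega . \tag{10}$$

Taking exponentially distributed lengths shows that (10) holds for almost all length vectors. By continuity it holds for all of them.

***Atoms do no harm —*** We now prove (3). We may condition on the lengths of the edges with $j_e=0$, and so treat them as constants.

First we smooth each law. Let $\xi$ have a smooth density supported in $[0,1]$, let $0<\varepsilon<\min(a,1)$, and replace $\ell$ by $\ell-\varepsilon\xi$. If the result is not positive, or if an independent event of probability $\varepsilon$ occurs, use instead an exponential variable of mean $\varepsilon$.

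The new law has the regularity assumed for (7). Its tail is the sum of two terms: $(1-\varepsilon)\,\mathbb EF(\lambda+\varepsilon\xi)$, and a multiple of $e^{-\lambda/\varepsilon}$ with coefficient at most one. If the old law satisfies (1), so does each term with its own density; for the first term this follows from the Cauchy–Schwarz inequality. The new law then satisfies (1) with $2B$ in place of $B$.

The heights are continuous in the lengths. By Fatou's lemma it therefore suffices to prove (3) for the smoothed laws, whose tails and densities we again call $F$ and $p$.

On each edge choose

$$\Phi=F+g,\qquad g(\lambda)=4Ba^2j^2e^{-\lambda/a},\qquad\Psi=p/2 .$$

Condition (1) with $2B$, together with $|j|\le1/(2a)$, gives

$$j^2F\le\frac g{2a^2},\qquad2j^2F^2\le\frac{pg}a,\qquad j^2\le\frac1{4a^2}. \tag{11}$$

We compare each weight with its value under (7). The (V) weights are unchanged, and $\Phi\ge F$. For an (E) move the derivative of $p$ cancels, and

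$$\kappa+2\Psi'=g/a^2-j^2(F+g)\ge0 .$$

This cancellation is why no monotonicity of $p$ is needed, and why the bound survives as $\varepsilon\to0$.

For the two arcs of an edge, $\varphi_\alpha-\Psi=p/2+g/a\mp j\Phi$. The sum of these two numbers is nonnegative. By (11) their product is at least

$$\frac{p^2}4+\Big(\frac{pg}a-2j^2F^2\Big)+g^2\Big(\frac1{a^2}-2j^2\Big)\ge\frac{p^2}4 .$$

So both numbers are nonnegative. By the inequality of arithmetic and geometric means, the two directions of a cycle of length $k$ together have weight at least

$$2\,[1-(-1)^k]\prod(p/2),$$

which is their weight under (7).

Hence $W(h)$ is pointwise at least the density of the heights. The sum rule (6) now gives

$$\mathbb E\,e^{\sum_ej_e\nabla_eh}\le\prod_e(1+4Ba^2j_e^2),$$

and (3) follows.

***The case of the cylinder —*** The cylinder is planar, with two end faces $x$ and $y$. Changing the boundary condition reverses the bonds along a dual path from $x$ to $y$. This replaces $T_0$ by $T_0\triangle\{x,y\}$. With $T=T_0\triangle\{x\}$ we therefore have

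$$\delta E=2(h_x-h_y).$$

There are $L$ edge-disjoint dual paths from $y$ to $x$, each with $L'$ edges. Put $j_e=2s/L$ along them and $j_e=0$ elsewhere. Then $\sum j_e\nabla_eh=s\,\delta E$ and $\sum j_e^2=4s^2L'/L$. Inequality (3) gives the first bound in (2), and expanding to second order in $s$ gives the other. This proves (a).

For (b), call an edge *short* if $\ell_e\le a$, and condition on the set of short edges. A short edge then satisfies (1) with $B=e\max\{1,1/(a\eta)\}$.

The short edges form a supercritical bond percolation. Hence, for some $c>0$ and large $L$, there are $k\ge cL$ edge-disjoint paths of short edges from $y$ to $x$ with probability at least $1-e^{-cL}$ ([15], Lemma 11.22).

Put $j_e=2s/k$ on these paths. They contain at most $2L^2$ edges in all, so (3) bounds the conditional mean of $\delta E^2$ by $64Ba^2/c^2$. This gives tightness.

On the exceptional event, $|\delta E|$ is at most twice the sum of the $L$ lengths along the reversed path. If $\mathbb EJ^2<\infty$, this event contributes $O(L^2e^{-cL})$ to $\Delta E^2$. This proves (b).

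***The case of the torus —*** Here the $T_0$-joins fall into four classes, distinguished by homology modulo 2. Each of the four choices of periodic or anti-periodic conditions selects one class [16]. It therefore suffices to show that every class contains a join that is not much longer than $\tau(T_0)$.

Fix a vertex $z$ of the dual torus and put $T=T_0\triangle\{z\}$. For each vertex $r$, choose a shortest $(T\triangle\{r\})$-join $I_r$. For an edge set $Q$ define

$$w_r(Q)=\ell(I_r\triangle Q)-\ell(I_r),$$

where $\ell(\cdot)$ is total length. This quantity is additive over edges. It is nonnegative on *closed* sets, meaning those with all degrees even. By (10) it is at least $-\Omega$ on every path.

*Cheap cycles exist for suitable roots.* For an edge $e=rr'$, the set $D_e=I_r\triangle I_{r'}\triangle\{e\}$ is closed. Since $|h_r-h_{r'}|\le\ell_e$, we have $w_r(D_e)\le2\ell_{\max}$. So $D_e$ splits into simple cycles, each with $w_r\le2\ell_{\max}$. The sets $D_e$ along any loop add up, modulo 2, to that loop. Hence these cycles span the homology.

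*They can be moved to the root $z$.* Let $C$ be one of these cycles, with root $r$. The set $I_r\triangle I_z$ contains a path $Q$ from $r$ to $z$ with $w_r(Q)\le h_z-h_r$.

If $Q$ avoids $C$, put $Q_1=Q$ and $Q_2=Q\cup C$. Otherwise, replace the part of $Q$ between its first and last visits to $C$ by either of the two routes around $C$, and call the results $Q_1$ and $Q_2$. The part removed has weight at least $-\Omega$, and each route has weight at most $2\ell_{\max}+\Omega$. In both cases

$$Q_1\triangle Q_2=C,\qquad w_r(Q_i)\le h_z-h_r+\Omega',\qquad\Omega'=2\Omega+2\ell_{\max}.$$

The closed sets $I_z\triangle I_r\triangle Q_i$ therefore have $w_z\le\Omega'$, and they differ by $C$. It follows that the simple cycles with $w_z\le\Omega'$ also span the homology.

*All four classes are reached.* Take two such cycles $C$ and $C'$ with independent classes. On the torus they must meet. Cut $C'$ at its vertices on $C$, obtaining edges of $C$ and chords of $C$.

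Each chord, completed along $C$, has a class that is well defined modulo the class of $C$. These classes add up to that of $C'$, so some chord has a nonzero class. Its two completions lie in the two classes different from $0$ and from that of $C$. The chord and each route along $C$ have weight at most $\Omega'+\Omega$.

Every class thus contains a join within $2(\Omega'+\Omega)$ of the optimum, and

$$|\delta E|\le24(\max h-\min h)+20\,\ell_{\max}. \tag{12}$$

Any two vertices $x,y$ of the torus are joined by a unit electric current $i$ with $|i_e|\le1$ and $\sum i_e^2\le C_0\ln L$, where $C_0$ is universal [17]. Apply (3) with $j=i/(2a\sqrt B)$, and sum over the $L^4$ pairs of vertices. This gives

$$\mathbb E\exp\frac{\max h-\min h}{2a\sqrt B}\le L^{C_0+4}.$$

Also $\mathrm{Prob}(\ell_{\max}>\lambda)\le2L^2Be^{-\lambda/a}$. Inserting these two bounds in (12) proves (c).

***Discussion —*** Part of the universality proposed in [5] is now a theorem. Broadening any positive fraction of the $\pm J$ couplings excludes a positive stiffness exponent. By (b), the distributions with bounded $\Delta E$ on the cylinder are dense, in total variation, among all symmetric distributions of finite variance.

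The proposition is not specific to the square lattice. On any planar lattice, under (1), it bounds the mean square energy of a pair of inserted frustrations by $32Ba^2$ times the effective resistance between them in the dual graph.

The order $1/f$ of the constant in (2) cannot be improved. For $L'=1$ the cylinder is a ring, and $|\delta E|=2\min|J|$. In the BB model this gives $\Delta E^2\ge4(1-f)^L$, which is of order one when $L\approx1/f$. The same ring shows that (2) is false for every distribution with a gap around $J=0$, including pure $\pm J$.

Gapped distributions, the discrete incommensurate ones and the two quantized classes of [5] therefore need an argument that uses more of the geometry of square samples. We have not found one, nor have we shown that $\Delta E$ tends to zero for the distributions treated here.

---

[1] A. J. Bray and M. A. Moore, J. Phys. C **17**, L463 (1984).

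[2] D. S. Fisher and D. A. Huse, Phys. Rev. B **38**, 386 (1988).

[3] H. Khoshbakht and M. Weigel, Phys. Rev. B **97**, 064410 (2018).

[4] A. K. Hartmann and A. P. Young, Phys. Rev. B **64**, 180404(R) (2001).

[5] C. Amoruso, E. Marinari, O. C. Martin and A. Pagnani, Phys. Rev. Lett. **91**, 087201 (2003); cond-mat/0305042.

[6] C. M. Newman and D. L. Stein, Phys. Rev. B **46**, 973 (1992).

[7] P. Contucci and C. Giardinà, J. Stat. Phys. **126**, 917 (2007).

[8] L.-P. Arguin, C. M. Newman, D. L. Stein and J. Wehr, J. Stat. Phys. **156**, 221 (2014).

[9] I. Bieche, R. Maynard, R. Rammal and J. P. Uhry, J. Phys. A **13**, 2553 (1980).

[10] J. Edmonds and E. L. Johnson, Math. Programming **5**, 88 (1973).

[11] A. Sebő, J. Combin. Theory B **49**, 10 (1990).

[12] Y. J. Chu and T. H. Liu, Sci. Sinica **14**, 1396 (1965); J. Edmonds, J. Res. Natl. Bur. Stand. **71B**, 233 (1967).

[13] G. Ray and A. Sen, *Minimal spanning arborescence*, arXiv:2401.13238.

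[14] C. Sabot, Probab. Theory Relat. Fields **151**, 297 (2011).

[15] G. Grimmett, *Percolation*, 2nd ed. (Springer, 1999).

[16] C. K. Thomas and A. A. Middleton, Phys. Rev. B **76**, 220406(R) (2007).

[17] R. Lyons and Y. Peres, *Probability on Trees and Networks* (Cambridge University Press, 2016), Chap. 2.
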